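\documentclass[12pt,leqno]{article}

\usepackage{geometry}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\usepackage[explicit]{titlesec}
\titleformat{\section}{\large\scshape\raggedright}{\thesection.}{0.5em}{#1}[\titlerule]

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{On the amenable groups that coarsely embed into $\HH^n\times\R^d$}
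\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this note we determine, for all $n\geq 3$ and $d\geq 0$, which finitely generated amenable groups admit a coarse embedding, or a regular map, to $\HH^n\times\R^d$. They are the virtually nilpotent groups of growth degree at most $n+d-2$, together with the groups that are virtually $\Z^{n+d-1}$. This turns Tessera's bound $n+d-1$ on the degree into a classification. We prove a rigidity theorem in the critical degree, and we show that every group of polynomial growth of degree $D$ coarsely embeds into $\R^{D+1}$. For instance, the Heisenberg group coarsely embeds into $\R^5$ and $\HH^6$, but not into $\HH^5$. We mention a consequence in Lorentz geometry.
\end{abstract}

\section{The result}

A horosphere in the real hyperbolic space $\HH^n$ is a coarsely embedded copy of $\R^{n-1}$. Together with Assouad's theorem \cite{As}, this shows that every group of polynomial growth coarsely embeds into some $\HH^n$. Tessera proved that no other finitely generated amenable group does \cite{Te}. Here we fix the target $\HH^n\times\R^d$ and ask exactly which amenable groups fit into it.

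Groups will be locally compact and compactly generated, and equipped with a word metric. Connected Lie groups will carry a left-invariant Riemannian metric instead. A map $f$ between such spaces is \emph{regular} \cite{BST,HMT} if, for some constant $C$, one has $\dist(f(x),f(y))\leq C\dist(x,y)+C$ and the preimage of every unit ball is covered by $C$ unit balls. Coarse embeddings are regular, and so are compositions of regular maps. Our starting point is the following.

\begin{theorem}[Tessera {\cite[Theorem 1.1]{Te}}]\label{thm:tessera}
Let $n\geq 2$, and let $P$ be a group of polynomial growth of degree $d$. A unimodular amenable group with a regular map to $\HH^n\times P$ has polynomial growth of degree at most $n+d-1$.
\end{theorem}

The bound is attained by $\R^{n+d-1}$ when $P=\R^d$. This leaves open which other groups of degree at most $n+d-1$ occur. Our main theorem gives the answer.

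\begin{theorem}\label{thm:main}
Let $n\geq 3$ and $d\geq 0$, and let $G$ be a unimodular amenable group. The following are equivalent.
\begin{itemize}
\item[(i)] $G$ coarsely embeds into $\HH^n\times\R^d$.
\item[(ii)] $G$ admits a regular map to $\HH^n\times\R^d$.
\item[(iii)] Either $G$ has polynomial growth of degree at most $n+d-2$, or $G$ is quasi-isometric to $\R^{n+d-1}$.
\end{itemize}
\end{theorem}

It combines a rigidity statement with a flexibility statement. Recall that a group $G$ of polynomial growth is quasi-isometric to a simply connected nilpotent Lie group $N$ \cite{Br}. The asymptotic cone of $N$ is the associated Carnot group, with a Carnot--Carath\'eodory metric \cite{Pa83}. Up to isomorphism this Carnot group depends only on $G$ \cite{Pa89}, and we denote it by $G_\infty$. If its layers are $V_1,V_2,\ldots$, then the growth degree of $G$ is $\sum_i i\dim V_i$ \cite{Gu}. The group $G_\infty$ is abelian if and only if $N$ is, that is, if and only if $G$ is quasi-isometric to a Euclidean space. For finitely generated $G$ this means that $G$ is virtually abelian.

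\begin{theorem}\label{thm:rigid}
Let $n\geq 3$, and let $P$ be a group of polynomial growth of degree $d$. Let $G$ be a unimodular amenable group with a regular map to $\HH^n\times P$. Then either $G$ has polynomial growth of degree at most $n+d-2$, or $G$ has polynomial growth and $G_\infty$ is isomorphic to $\R^{n-1}\times P_\infty$.
\end{theorem}

\begin{theorem}\label{thm:embed}
A group $G$ of polynomial growth of degree $D$ coarsely embeds into $\R^{D+1}$. More precisely, for every $\alpha<1$ there are a map $f:G\to\R^{D+1}$ and a constant $C$ such that, for all $x\neq y$ in $G$,
\[C^{-1}\dist(x,y)^\alpha-C\leq |f(x)-f(y)|\leq C\dist(x,y)+C.\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Coarse embeddings are regular, so (i) implies (ii). Theorem \ref{thm:rigid} with $P=\R^d$ shows that (ii) implies (iii). Under (iii), $G$ coarsely embeds into $\R^{n+d-1}$, either by Theorem \ref{thm:embed} or trivially. Using a horosphere, we obtain (i).
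\end{proof}

In particular we get the exact dimensions needed to embed a group of polynomial growth.

\begin{corollary}\label{cor:dim}
Let $G$ have polynomial growth of degree $D$, with $G_\infty$ non-abelian. Then $G$ coarsely embeds into $\R^k$ if and only if $k\geq D+1$, and into $\HH^k$ if and only if $k\geq D+2$. The same holds for regular maps.
\end{corollary}

\begin{proof}
The embeddings come from Theorem \ref{thm:embed}. A regular map to $\R^D$ or to $\HH^{D+1}$ is excluded by Theorem \ref{thm:main} with $n=D+1$ and $d=0$, which applies since $D\geq 4$.
\end{proof}

Let us compare this with earlier work. Theorem \ref{thm:tessera} followed results on solvable groups by Hume and Sisto \cite{HS} and by Le Coz and Gournay \cite{CG}. Its proof uses the separation profile of $\HH^n\times P$, computed by Hume, Mackay and Tessera \cite{HMT}. Separation and Poincar\'e profiles cannot give Theorem \ref{thm:rigid}, because for groups of polynomial growth they depend only on the degree. The closest rigidity result that we know is due to Cohen and Pengitore \cite{CP}: a Lipschitz injection between finitely generated nilpotent groups of equal growth degree forces their Carnot groups to be isomorphic. This is essentially the case of Theorem \ref{thm:rigid} where the image lies in the product of a horosphere with $P$, and it accounts for the Euclidean lower bound in Corollary \ref{cor:dim}. In a related direction, Illingworth, Norin and Steiner \cite{INS} recently showed that the Heisenberg group is not contained in a product of four trees of linear growth and a finite clique.

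On the side of embeddings, Naor and Neiman \cite{NN} bound the dimension in Assouad's theorem by a multiple of the logarithm of the doubling constant. Tao \cite{Tao} and Ryoo \cite{Ry} embed snowflakes of Carnot groups with optimal distortion, in a bounded but much larger dimension than $D+1$. These works give bi-Lipschitz embeddings of snowflakes, which we do not claim. What is new in Theorem \ref{thm:embed} is the optimal dimension.

The difficulty in Theorem \ref{thm:rigid} is that one cannot usefully pass to the asymptotic cone of $\HH^n$, which is a tree. We look instead at the image of a large ball from its barycenter, in the ball model. Projecting to the boundary is an idea from \cite{BST,HMT}, and the balancing argument goes back to Hersch \cite{He}. We show that a definite proportion of the ball converges to the domain of a Lipschitz map to $S^{n-1}\times P_\infty$ whose image has positive measure. As in \cite{CP}, Pansu differentiation then finishes the proof.

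Theorem \ref{thm:embed} is proved by iterated corrugations in the manner of Nash and Kuiper \cite{Na,Ku}. Iterations inspired by Nash were already used for nilpotent groups in \cite{Tao,Ry}. Our main point is a corrugation which wastes almost no volume: it stretches one direction by a factor $S$, and thins one normal direction by little more than $S$ (Proposition \ref{prop:corr}).

We do not settle the case $n=2$ completely. Theorems \ref{thm:tessera} and \ref{thm:embed} decide whether $G$ embeds into $\HH^2\times\R^d$, except when $G$ has degree exactly $d+1$ and $G_\infty$ is non-abelian. The first undecided instance is the following.

\begin{question}
Does the three-dimensional Heisenberg group admit a regular map to $\HH^2\times\R^3$?
\end{question}

\section{A consequence in Lorentz geometry}

Let $M$ be a smooth compact Lorentz manifold of dimension $n+1\geq 3$. Gromov observed that closed subgroups of $\Iso(M)$ coarsely embed into $\HH^n$ (see \cite[\S 2]{Fr}). Using Theorem \ref{thm:tessera}, Frances proved that a discrete finitely generated subgroup of $\Iso(M)$ without non-abelian free subgroups is virtually nilpotent, of growth degree at most $n-1$ \cite[Theorem B]{Fr}. We can now describe the case of equality.

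\begin{corollary}
Let $\Gamma$ be a discrete finitely generated subgroup of $\Iso(M)$ without non-abelian free subgroups. Then $\Gamma$ is either virtually $\Z^{n-1}$, or virtually nilpotent of growth degree at most $n-2$.
\end{corollary}

\begin{proof}
By Frances' theorem we may assume that $\Gamma$ is virtually nilpotent of degree $n-1$. If $n=2$, it is virtually $\Z$. If $n\geq 3$, apply Theorem \ref{thm:main} with $d=0$ to Gromov's embedding.
\end{proof}

\section{The proof: rigidity ...}

We now prove Theorem \ref{thm:rigid}. Write $\mathcal H^D$ for the $D$-dimensional Hausdorff measure. The key step is the following.

\begin{proposition}\label{prop:limit}
Let $n\geq 3$, and let $N$ and $P$ be simply connected nilpotent Lie groups of growth degrees $D=n+d-1$ and $d$. Suppose that there is a regular map $N\to\HH^n\times P$. Then there are a compact set $\Omega\subset N_\infty$ and a Lipschitz map $\Phi:\Omega\to S^{n-1}\times P_\infty$ such that $\mathcal H^D(\Phi(\Omega))>0$.
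\end{proposition}

Let $(h,p):N\to\HH^n\times P$ be the regular map. After moving $h$ by a bounded distance, we may assume that it is smooth and Lipschitz. To do so, take a net $(x_i)$ in $N$ and an associated smooth partition of unity $(\psi_i)$ with bounded multiplicity and bounded gradients. In the hyperboloid model, replace $h$ by the radial projection of $\sum_i\psi_i\,h(x_i)$.

For an integer $R\geq 1$, let $B=B(1,R)\subset N$, write $kB=B(1,kR)$, and put $\mu_R=R^{-D}\vol$. In this section constants do not depend on $R$. Note that $\mu_R(B)$ and $\mu_R(100B)$ are bounded above and below by positive constants.

The function $z\mapsto\int_B\log\cosh\big(\frac12\dist(z,h(x))\big)\,dx$ is smooth and proper on $\HH^n$. Identify $\HH^n$ with the Poincar\'e ball $\BB^n\subset\R^n$ so that it attains its minimum at $0$, and let $h_R:N\to\BB^n$ be the map $h$ read in this model. Since $|z|=\tanh(\frac12\dist(0,z))$, the vanishing of the gradient at $0$ says that
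\begin{equation}\label{eq:bary}
\int_B h_R\,d\mu_R=0 .
\end{equation}
Put $a_R=R(1-|h_R|)$. As $h$ is Lipschitz for the hyperbolic metric, the gradient of the $\R^n$-valued function $h_R$ satisfies
\begin{equation}\label{eq:grad}
|\nabla h_R|\leq Ca_R/R .
\end{equation}
Regularity enters through the next estimate, in which $\mu_R$ is understood as an outer measure.

\begin{lemma}\label{lem:count}
Let $\xi\in\R^n$, $q\in P$, and let $\lambda,s>0$ satisfy $sR\geq\max(1,\lambda)$. Then
\[\mu_R\big\{x\in N:\ a_R(x)\geq\lambda,\ |h_R(x)-\xi|\leq s,\ \dist(p(x),q)\leq sR\big\}\leq C\lambda^{1-n}s^D .\]
\end{lemma}

\begin{proof}
Put $t=\lambda/R\leq s$. We claim that
\[W=\{z\in\BB^n:\ 1-|z|\geq t,\ |z-\xi|\leq s\}\]
is covered by $C(s/t)^{n-1}$ hyperbolic unit balls. If some $z\in W$ has $1-|z|\geq 4s$, then $W$ has bounded hyperbolic diameter. Otherwise $W$ is contained in the union of the shells $2^jt\leq 1-|z|<2^{j+1}t$ with $j\geq0$ and $2^jt\leq 4s$. Its part in the $j$-th shell is covered by $C(2^{-j}s/t)^{n-1}$ unit balls, and summing over $j$ gives the claim.

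The ball $B(q,sR)\subset P$ is covered by $C(sR)^d$ unit balls. By regularity, the preimage of $W\times B(q,sR)$ has volume at most $C(sR/\lambda)^{n-1}(sR)^d$. Now divide by $R^D$.
\end{proof}

We shall use three standard facts about $N$, whose volume is doubling at all scales. The first is the Poincar\'e inequality \cite[\S 5.6]{SC}: for smooth $u$ and any ball $B'$ of radius $r$, with $u_{B'}$ the average of $u$ on $B'$,
\[\int_{B'}|u-u_{B'}|\leq Cr\int_{3B'}|\nabla u| .\]
The second is that the Hardy--Littlewood maximal operator $\mathcal M$ is of weak type $(1,1)$. The third is the pointwise form of the Poincar\'e inequality \cite[Theorem 3.2]{HK}: for $x,y\in 3B$,
\begin{equation}\label{eq:haj}
|u(x)-u(y)|\leq C\dist(x,y)\big(\mathcal M(1_{100B}|\nabla u|)(x)+\mathcal M(1_{100B}|\nabla u|)(y)\big).
\end{equation}

\begin{lemma}\label{lem:good}
There are constants $c_0,\lambda_0,\Lambda>0$ and sets $\Omega_R\subset 3B$ with $\mu_R(\Omega_R)\geq c_0$, on which $\lambda_0\leq a_R\leq\Lambda$ and $h_R$ is $(C/R)$-Lipschitz.
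\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:count} with $\xi=0$, $q=p(1)$, and a constant $s\geq1$ such that $p(100B)\subset B(q,sR)$. We get
\[\mu_R\{x\in 100B:\ a_R(x)\geq\lambda\}\leq C\lambda^{1-n}\]
for all $\lambda>0$, the set being empty when $\lambda>R$. Since $n-1\geq 2$, it follows that
\begin{equation}\label{eq:moment}
\int_{100B}a_R^{3/2}\,d\mu_R\leq C .
\end{equation}
This is where we need $n\geq 3$. On the other hand, by \eqref{eq:bary}, \eqref{eq:grad} and the Poincar\'e inequality,
\[\mu_R(B)-\frac1R\int_Ba_R\,d\mu_R=\int_B|h_R|\,d\mu_R\leq C\int_{3B}a_R\,d\mu_R .\]
So $\int_{3B}a_R\,d\mu_R\geq 1/C$. By \eqref{eq:moment} and H\"older's inequality, for every $\lambda_0>0$,
\[1/C\leq\lambda_0\,\mu_R(3B)+C\,\mu_R\{x\in 3B:\ a_R(x)\geq\lambda_0\}^{1/3}.\]
Fixing $\lambda_0$ small enough, we find that the last set has measure at least some constant $2c_0>0$.

Let $M_R=\mathcal M(1_{100B}\,a_R)$. By \eqref{eq:moment} and the weak type inequality, there is a constant $\Lambda$ with $\mu_R\{M_R>\Lambda\}\leq c_0$. Define
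\[\Omega_R=\{x\in 3B:\ a_R(x)\geq\lambda_0,\ M_R(x)\leq\Lambda\}.\]
Then $\mu_R(\Omega_R)\geq c_0$. Since $a_R$ is continuous, $a_R\leq M_R\leq\Lambda$ on $\Omega_R$. The Lipschitz bound follows from \eqref{eq:grad} and \eqref{eq:haj}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:limit}]
Fix a non-principal ultrafilter $\omega$ on $\N$. With base points $1$ and $p(1)$, the ultralimits of $(N,\dist/R)$ and $(P,\dist/R)$ are $N_\infty$ and $P_\infty$. Let $\Omega\subset N_\infty$ be the ultralimit of the sets $\Omega_R$. It is closed and bounded, hence compact. For $x\in\Omega$ represented by points $x_R\in\Omega_R$, put
\[\Phi(x)=\big(\lim_\omega h_R(x_R),\ \lim_\omega p(x_R)\big).\]
By Lemma \ref{lem:good}, $\Phi$ is well defined and Lipschitz. Its first component takes values in $S^{n-1}$, because $1-|h_R|\leq\Lambda/R$ on $\Omega_R$.

Suppose that $\Phi(\Omega)$ is covered by finitely many open balls, of radii $s_i$ and centers $(\xi_i,q_i)$. Write $q_i=\lim_\omega q_{i,R}$. For $\omega$-almost every $R$, each $x\in\Omega_R$ satisfies
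\[|h_R(x)-\xi_i|\leq s_i\quad\text{and}\quad\dist(p(x),q_{i,R})\leq s_iR\]
for some $i$. Indeed, a sequence of counterexamples would define a point of $\Omega$ whose image is not covered. Taking $R$ large and applying Lemma \ref{lem:count}, we obtain
\[c_0\leq\mu_R(\Omega_R)\leq C\lambda_0^{1-n}\sum_is_i^D .\]
As $\Phi(\Omega)$ is compact, this proves that $\mathcal H^D(\Phi(\Omega))>0$.
\end{proof}

To conclude we use Pansu's differentiation theorem \cite{Pa89} and the area formula, as proved by Magnani \cite{Ma} for maps defined on measurable sets. Let $\Phi$ be a Lipschitz map from a measurable subset of a Carnot group of Hausdorff dimension $D$ to another Carnot group. Then at almost every point $\Phi$ has a differential, which is a homomorphism commuting with dilations. Moreover, the $\mathcal H^D$-measure of the image is at most the integral of the Jacobian, and the Jacobian vanishes wherever the differential is not injective.

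\begin{proof}[Proof of Theorem \ref{thm:rigid}]
By Theorem \ref{thm:tessera}, we may assume that $G$ has polynomial growth of degree exactly $D=n+d-1$. Replace $G$ and $P$ by quasi-isometric simply connected nilpotent Lie groups, and apply Proposition \ref{prop:limit}. The sphere is a finite union of closed sets which are bi-Lipschitz to subsets of $\R^{n-1}$. So some compact subset of $G_\infty$ has a Lipschitz map to $\R^{n-1}\times P_\infty$ whose image has positive $\mathcal H^D$-measure.

By the area formula, there is an injective homomorphism $G_\infty\to\R^{n-1}\times P_\infty$ commuting with dilations. It sends each layer injectively into the layer of the same index. Since $\sum_ii\dim V_i=D$ for both groups, it is an isomorphism.
\end{proof}

\section{... and flexibility}

It remains to prove Theorem \ref{thm:embed}. Let $N$ be a simply connected nilpotent Lie group of dimension $m$. We view elements of its Lie algebra $\n$ as left-invariant vector fields. For a left-invariant metric $g$, put
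\[\kappa(g)=\max\{|[Z,W]|_g:\ |Z|_g=|W|_g=1\}.\]
Multiplying all lengths by $t$ divides $\kappa$ by $t$. When $\kappa(g)$ is small, the Baker--Campbell--Hausdorff formula shows that, in exponential coordinates on a ball of fixed radius, the group law and the metric are $O(\kappa(g))$-close in $C^1$ to the Euclidean ones. We also have $\|\Ad(\exp Z)-\mathrm{id}\|\leq e^{\kappa(g)|Z|}-1$.

Write $I_\rho=(-\rho,\rho)$. A smooth map between Riemannian manifolds of the same dimension will be called a \emph{$K$-embedding} if it is injective and all singular values of its differential lie in $[1/K,K]$. Here is the key result.

\begin{proposition}\label{prop:corr}
There is a constant $A\geq2$, depending only on $m$, with the following property. Let $g$ be a left-invariant metric on $N$, let $X\in\n$ be a unit vector, and let $S\geq A$. Let $g^S$ be obtained from $g$ by multiplying lengths by $S$ along $X$, leaving $X^\perp$ unchanged and orthogonal to $X$. Suppose that $\eta,\rho>0$ satisfy
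\[1/S\leq\eta\leq 1/A\qquad\text{and}\qquad\rho\,\kappa(g)\leq S^{-10},\]
and put $\rho'=AS\rho/\eta$. Then there is an $e^{A\eta}$-embedding
\[E:(N,g^S)\times I_\rho\to(N,g)\times I_{\rho'}\]
of the form $E(x,t)=\big(x\exp(\theta(x,t)X),\,\zeta(x,t)\big)$, with $|\theta|\leq\rho'$ and $|\zeta|<\rho'/2$.
\end{proposition}

The $1$-form dual to $X$ need not be closed, so we cannot use a periodic corrugation with a global phase. Instead we raise long thin ``fingers'' over disjoint local cross-sections of the flow of $X$, and then reparametrize the flow lines. The first lemma provides the cross-sections. Until the end of the proof of Proposition \ref{prop:corr}, all constants depend only on $m$.

\begin{lemma}\label{lem:boxes}
There are $\delta\in(0,1)$ and $\kappa_0,C>0$ with the following property. Suppose that $\kappa(g)\leq\kappa_0$ and $|X|_g=1$, and let $Q=\{(y,s)\in X^\perp\times\R:|y|<1,\ |s|<1\}$. Then there is a discrete family of points $x_i\in N$ such that the maps $\phi_i(y,s)=x_i\exp(y)\exp(sX)$ satisfy:
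\begin{itemize}
\item[(a)] each $\phi_i$ is $2$-bi-Lipschitz on $Q$, and each point lies in at most $C$ of the boxes $\phi_i(Q)$;
\item[(b)] the sets $\phi_i(\frac12Q)$ cover $N$;
\item[(c)] the thin boxes $\phi_i(Q\cap\{|s|<\delta\})$ are pairwise disjoint.
\end{itemize}
\end{lemma}

\begin{proof}
Let $z_1,z_2,\ldots$ be a maximal $\frac1{10}$-separated subset of $N$. We take $x_i=z_i\exp(s_iX)$ with $|s_i|\leq\frac1{10}$. If $\kappa_0$ is small, then (a) and (b) hold for every such choice, by comparison with Euclidean space. For the same reason, a ball of radius $5$ contains at most $C_0=C_0(m)$ of the points $z_j$. Fix $\delta$ with $6\delta C_0<\frac15$.

We choose the $s_i$ inductively. The $i$-th box can meet the $j$-th only if $\dist(z_i,z_j)<5$. For such $j<i$, consider the function $x\mapsto\langle\log(z_i^{-1}x),X\rangle$, and let $t_j$ be its value at $x_j$. On the $j$-th thin box this function is within $\delta+O(\kappa_0)$ of $t_j$. On the $i$-th thin box it is within $\delta+O(\kappa_0)$ of $s_i$. By the choice of $\delta$, we can pick $s_i$ at distance at least $3\delta$ from all these $t_j$. This gives (c), provided that $\kappa_0$ is small compared with $\delta$.
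\end{proof}

The second lemma provides the fingers, with the same $\delta$.

\begin{lemma}\label{lem:finger}
There are a constant $C$ and a smooth family of curves $\gamma_a:\R\to\R^2$, for $a\geq0$, with the following properties. Here $\nu_a$ is the positive unit normal and $\Gamma_a(s,t)=\gamma_a(s)+t\nu_a(s)$.
\begin{itemize}
\item[(a)] $\gamma_a(s)=(s,0)$ if $|s|\geq\delta/2$, or if $a$ is close to $0$.
\item[(b)] $|\gamma_a'|\geq1/C$, and the curvature of $\gamma_a$ is bounded by $C$.
\item[(c)] $\Gamma_a$ maps $I_\delta\times I_{1/C}$ injectively into $I_\delta\times\R$.
\item[(d)] On $I_\delta\times I_{1/C}$, the functions $\Gamma_a$ and $|\gamma_a'|$ and their first derivatives in $s$ and $t$ are bounded by $C(1+a)$. Their derivatives in $a$ are bounded by $C$.
\item[(e)] The excess length $\ell(a)=\int_\R(|\gamma_a'(s)|-1)\,ds$ satisfies $|\ell(a)-a|\leq C$.
\end{itemize}
\end{lemma}

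\begin{proof}
Fix a smooth embedded regular curve $\gamma$, equal to $(s,0)$ for $|s|\geq\delta/2$, in the shape of a rounded rectangular bump. That is, its first coordinate is odd and non-decreasing, its second coordinate is even and non-decreasing on $(-\infty,0]$, and it is vertical on some interval $J\subset(-\delta/2,0)$, hence also on $-J$. Let $\beta$ be a smooth even function, non-decreasing on $(-\infty,0]$, equal to $0$ to the left of $J$ and to $1/2$ between $J$ and $-J$.

Choose smooth functions $b:[0,\infty)\to[0,1]$ and $b^+:[0,\infty)\to[0,\infty)$ such that $b=0$ near $0$, $b=1$ on $[1,\infty)$, $b^+=0$ on $[0,1]$, and $b^+(a)=a$ for $a\geq2$. Set
\[\gamma_a(s)=(1-b(a))\,(s,0)+b(a)\,\gamma(s)+b^+(a)\,(0,\beta(s)).\]
Property (a) is clear. If $b(a)<1$, the first coordinate of $\gamma_a$ has positive derivative. So for $a\leq1$ we have a compact family of embedded regular curves, whose first coordinate lies in $[-\delta/2,\delta/2]$ when $|s|\leq\delta/2$. Properties (b)--(e) follow in this range by compactness.

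For $a\geq1$, the curve $\gamma_a$ is $\gamma$ with its two vertical sides lengthened by $b^+(a)/2$. Its normal $\nu_a(s)$ and its curvature do not depend on $a$, its speed is at least that of $\gamma$, and $\ell(a)=\ell(1)+b^+(a)$. This gives (b), (d) and (e). Finally, a thin tube around $\gamma_a$ is obtained by cutting the tube around $\gamma$ along a horizontal line and inserting two disjoint vertical strips. This gives (c).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:corr}]
The constant $A$ will be chosen last. Multiplying all lengths by $\eta/\rho$, we may assume that
\[\rho=\eta,\qquad\rho'=AS,\qquad\kappa(g)\leq S^{-9}.\]
Let $g^*$ be obtained from $g$ by dividing lengths in $X^\perp$ by $S^4$. Then $|Z|_{g^*}\leq|Z|_g\leq S^4|Z|_{g^*}$, so that $\kappa(g^*)\leq S^8\kappa(g)\leq1/S$. We apply Lemma \ref{lem:boxes} to $g^*$. In Steps 1 and 2, all derivatives are measured with $g^*$. Let $\varphi_s(x)=x\exp(sX)$ be the flow of $X$. Then $\|d\varphi_s\|\leq e^{|s|/S}$, and $X=\partial_s$ in each chart $\phi_i$.

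\medskip
\noindent\emph{Step 1: raising the fingers.}
By Lemma \ref{lem:boxes}(a) and (b), there is a smooth partition of unity $(\psi_i)$ with $\psi_i$ compactly supported in the $i$-th box and $|d\psi_i|\leq C$. In the chart $\phi_i$, put
\[a_i(y)=S\int_{-1}^1\psi_i(y,s)\,ds .\]
This function has compact support in $\{|y|<1\}$, and $0\leq a_i\leq2S$ and $|da_i|\leq CS$. Define $\Psi:N\times I_\eta\to N\times\R$ to be the identity outside the thin boxes. Over the $i$-th thin box, set
\[\Psi(y,s,t)=\big(y,\ \Gamma_{a_i(y)}(s,t)\big).\]
This map is smooth by Lemma \ref{lem:finger}(a). It preserves each plane $\varphi_\R(x)\times\R$. The thin boxes cut each flow line in disjoint intervals, so $\Psi$ is injective by Lemma \ref{lem:finger}(c). We can write $\Psi(x,t)=(\varphi_{\theta_0(x,t)}(x),\zeta_0(x,t))$, where by Lemma \ref{lem:finger}(d)
\begin{equation}\label{eq:psi}
|\theta_0|,\ |\zeta_0|,\ |d\theta_0|,\ |d\zeta_0|\leq CS .
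\end{equation}
Let $\lambda_i(y,s)=|\gamma'_{a_i(y)}(s)|-1$, extended by zero outside the $i$-th thin box. Then $\lambda=1+\sum_i\lambda_i$ is the speed at which $\Psi$ traverses the flow lines of $N\times\{0\}$. It satisfies $\lambda\geq1/C$ and $|d\lambda|\leq CS$.

\medskip
\noindent\emph{Step 2: making the speed almost constant.}
Fix a smooth function $\chi$ with compact support in $(-1,1)$ and integral $1$. In the $i$-th box, put
\[\sigma_i=S\psi_i+\big(\ell(a_i(y))-a_i(y)\big)\chi(s),\]
and let $\sigma=1+\sum_i\sigma_i$. By Lemma \ref{lem:finger}(e) and the bounded overlap of the boxes,
\begin{equation}\label{eq:sigma}
|\sigma-S|\leq C .
\end{equation}
In particular $\sigma>0$ if $A$ is large. For each $y$, both $\lambda_i(y,\cdot)$ and $\sigma_i(y,\cdot)$ have integral $\ell(a_i(y))$. Therefore
\[u_i(y,s)=\int_{-1}^s(\lambda_i-\sigma_i)(y,s')\,ds'\]
has compact support in the $i$-th box. The function $u=\sum_iu_i$ satisfies $Xu=\lambda-\sigma$ and $|u|,|du|\leq CS$.

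Since $\lambda\geq1/C$, there is a unique function $\tau$ on $N$ such that
\begin{equation}\label{eq:tau}
\int_0^{\tau(x)}\lambda(\varphi_s(x))\,ds=-u(x).
\end{equation}
It is smooth, and $|\tau|\leq CS$. Put $T(x)=\varphi_{\tau(x)}(x)$. Differentiating \eqref{eq:tau} along $X$ gives $\lambda(T(x))(1+X\tau(x))-\lambda(x)=-Xu(x)$, that is,
\begin{equation}\label{eq:speed}
\lambda(T(x))\,(1+X\tau(x))=\sigma(x).
\end{equation}
So $T$ is increasing on each flow line, and hence injective. Now differentiate \eqref{eq:tau} in an arbitrary direction. Since $\|d\varphi_s\|\leq C$ for $|s|\leq|\tau(x)|$, we get
\[|d\tau|\leq C\big(|du|+|\tau|\sup|d\lambda|\big)\leq CS^2,\qquad\text{and so}\qquad\|dT\|\leq CS^2 .\]

Define $E(x,t)=\Psi(T(x),t)$. This map is injective and has the required form, with $\theta(x,t)=\tau(x)+\theta_0(T(x),t)$ and $\zeta(x,t)=\zeta_0(T(x),t)$. By \eqref{eq:psi},
\begin{equation}\label{eq:theta}
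|\theta|,\ |\zeta|\leq CS\qquad\text{and}\qquad|d\theta|,\ |d\zeta|\leq CS^3 .
\end{equation}

\medskip
\noindent\emph{Step 3: the differential.}
We return to the metric $g$. One has $\partial_s\Gamma_a=(1-tk)\gamma_a'$, where $k$ is the signed curvature, and $\partial_t\Gamma_a=\nu_a$. Also $dT(X)=(1+X\tau)X$. By \eqref{eq:speed}, at each point there is an orthonormal basis $(\mathbf u,\mathbf v)$ of the plane spanned by $X$ and $\partial_t$ such that
\[dE(X/S)=\frac\sigma S\,(1-tk)\,\mathbf u,\qquad dE(\partial_t)=\mathbf v .\]
Here $k=0$ if $T(x)$ lies in no thin box. By \eqref{eq:sigma}, and because $|t|<\eta$ and $1/S\leq\eta$, the coefficient of $\mathbf u$ is within $C\eta$ of $1$.

Next let $Y\in X^\perp$ with $|Y|_g=1$. Then
\[dE(Y)=\Ad(\exp(-\theta X))Y+(Y\theta)X+(Y\zeta)\partial_t .\]
Since $|Y|_{g^*}=S^{-4}$, \eqref{eq:theta} gives $|Y\theta|,|Y\zeta|\leq C/S$. Since $\kappa(g)|\theta|\leq CS^{-8}$, the first term is within $C/S$ of $Y$.

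Let $Y_1,\ldots,Y_{m-1}$ be an orthonormal basis of $X^\perp$. We have shown that $dE$ sends the orthonormal basis $(X/S,\partial_t,Y_1,\ldots,Y_{m-1})$ of the source to within $C\eta$ of the orthonormal basis $(\mathbf u,\mathbf v,Y_1,\ldots,Y_{m-1})$ of the target. If $A$ is large enough, $E$ is therefore an $e^{A\eta}$-embedding, and \eqref{eq:theta} gives $|\theta|\leq AS$ and $|\zeta|<AS/2$.
\end{proof}

We now iterate. Flattening $N$ up to scale $r$ requires a total stretch of $r^{D-m}$. Spread over $D-m+1$ normal directions, this costs a thickness smaller than a power $r^\beta$ with $\beta<1$. That margin is what allows Proposition \ref{prop:corr} to be applied indefinitely.

\begin{proof}[Proof of Theorem \ref{thm:embed}]
We may assume that $\alpha>0$ and that $G=N$ is a non-abelian simply connected nilpotent Lie group. Constants may now depend on $N$ and $\alpha$.

Choose a basis $e_1,\ldots,e_m$ of $\n$ adapted to the lower central series, with weights $w_i\geq1$. Thus $[e_i,e_j]$ is a combination of the $e_l$ with $w_l\geq w_i+w_j$, and $D=\sum_iw_i$. For $r\geq1$, let $g_r$ be the left-invariant metric for which the $e_i$ are orthogonal and $|e_i|=r^{1-w_i}$. We take $g_1$ as the metric of $N$. Computing the structure constants in the orthonormal basis $(r^{w_i-1}e_i)$, we find
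\begin{equation}\label{eq:kappa}
\kappa(g_r)\leq C/r .
\end{equation}
Hence there is $\eps_1\in(0,\frac12)$ such that, for all $r\geq1$, the map $\log:(N,g_r)\to(\n,g_r)$ is $2$-bi-Lipschitz on the ball of radius $\eps_1r$ about $1$. A point of that ball has the form $\exp(\sum t_ie_i)$ with $|t_i|\leq r^{w_i}$. By Guivarc'h's estimate \cite{Gu}, such a point is at $g_1$-distance at most $C_1r$ from $1$, for some constant $C_1$. Therefore
\begin{equation}\label{eq:box}
\dist_{g_1}(x,y)>C_1r\quad\Longrightarrow\quad\dist_{g_r}(x,y)\geq\eps_1r .
\end{equation}

Put $c=D-m+1\geq2$ and $q=c(c-1)$. Choose $0<\eps<1/(c-1)$ such that $\beta=(1+\eps)(c-1)/c$ lies in $(\alpha,1)$. Fix $S_0\geq A$ with $AS_0^{-\eps}\leq1/A$. For a small $\rho_0>0$ to be specified, define
\[S_k=2^kS_0,\qquad\eta_k=AS_k^{-\eps},\qquad r_0=1,\qquad r_{k+1}=S_k^c\,r_k,\qquad\rho_k=\rho_0r_k^\beta ,\]
and consider the $(D+1)$-dimensional manifolds
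\[\mathcal Y_k=(N,g_{r_k})\times(I_{\rho_k})^c .\]

We construct a map $E_k:\mathcal Y_k\to\mathcal Y_{k+1}$ in $q$ steps. Form a list of $c-1=\sum_i(w_i-1)$ vectors in which $e_i$ appears $w_i-1$ times. There is one step for each of the $c$ interval factors and each entry $e_i$ of the list. At this step, let $g$ be the current metric on $N$ with the length of $e_i$ divided by $S_k$, and let $X=e_i/|e_i|_g$. The current metric is then $g^{S_k}$. Apply Proposition \ref{prop:corr}, with $S=S_k$ and $\eta=\eta_k$, to $N$ and the chosen interval, leaving the other coordinates alone. The length of that interval is multiplied by $AS_k/\eta_k=S_k^{1+\eps}$. After the $q$ steps, $|e_i|$ has been divided by $S_k^{c(w_i-1)}$, and each interval has been multiplied by $S_k^{(1+\eps)(c-1)}=S_k^{c\beta}$. So we do arrive in $\mathcal Y_{k+1}$.

Let us check the hypotheses. We have $1/S_k\leq\eta_k\leq1/A$. Each intermediate metric $g$ satisfies $|Z|_{g_{r_{k+1}}}\leq|Z|_g\leq S_k^q|Z|_{g_{r_{k+1}}}$, so $\kappa(g)\leq CS_k^q/r_{k+1}$ by \eqref{eq:kappa}. Each intermediate half-length is at most $\rho_{k+1}$. It is thus enough that
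\[C\rho_0\,S_k^{q+10}\,r_{k+1}^{\beta-1}\leq1\qquad\text{for all }k .\]
Since $r_{k+1}\geq2^{k(k+1)/2}$ and $\beta<1$, this holds if $\rho_0$ is small enough. We also require that $(4q+1)\rho_0\leq\eps_1$.

Put $K=\exp(qA\sum_k\eta_k)<\infty$. Every composition $E_{l-1}\circ\cdots\circ E_k$ is a $K$-embedding. Define
\[F_k:N\to\mathcal Y_k,\qquad F_k(x)=E_{k-1}\circ\cdots\circ E_0(x,0).\]
This map is $K$-Lipschitz, and by the bound on $\zeta$ it takes values in $N\times(I_{\rho_k/2})^c$. We claim that for $l\geq k\geq1$,
\begin{equation}\label{eq:lower}
\dist_{g_1}(x,y)>C_1r_k\quad\Longrightarrow\quad\dist_{\mathcal Y_l}(F_l(x),F_l(y))\geq\rho_k/2K .
\end{equation}

The metrics on $N$ decrease along the construction. So the bound on $\theta$ shows that the $N$-coordinate of $F_k(x)$ is at $g_{r_k}$-distance at most $q(\rho_1+\cdots+\rho_k)\leq2q\rho_k$ from $x$, and likewise for $y$. By \eqref{eq:box},
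\[\dist_{\mathcal Y_k}(F_k(x),F_k(y))\geq\eps_1r_k-4q\rho_k\geq\rho_k .\]
Let $U\subset\mathcal Y_k$ be the open ball of radius $\rho_k/2$ about $F_k(x)$. Its closure $\overline U$ is compact and does not contain $F_k(y)$. Let $H=E_{l-1}\circ\cdots\circ E_k$. Then $H(U)$ is open, $H(\overline U)$ is compact, and $F_l(y)\notin H(\overline U)$ because $H$ is injective. Any path from $F_l(x)$ to $F_l(y)$ must therefore leave $H(U)$. Up to its first exit time, it is the image under $H$ of a path from the center of $U$ to its boundary. So its length is at least $\rho_k/2K$, which proves \eqref{eq:lower}.

Finally, translate the $N$-coordinate of $F_l$ on the left so that its value at $1$ is the identity, apply $\log$, and identify $(\n,g_{r_l})$ isometrically with $\R^m$. After a translation of $\R^c$, we obtain a map $f_l$ to $\R^{m+c}=\R^{D+1}$ with $f_l(1)=0$. On the ball of radius $\eps_1r_l/K$ about $1$, it is $2K$-Lipschitz and satisfies \eqref{eq:lower} with $4K$ in place of $2K$. By the Arzel\`a--Ascoli theorem, a subsequence converges to a $2K$-Lipschitz map $f:N\to\R^{D+1}$ such that, for all $k\geq1$,
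\[\dist_{g_1}(x,y)>C_1r_k\quad\Longrightarrow\quad|f(x)-f(y)|\geq\rho_0r_k^\beta/4K .\]
Since $\log r_{k+1}/\log r_k\to1$ and $\beta>\alpha$, this gives the required lower bound.
\end{proof}

\end{document}
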